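\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\SDP}{\mathrm{SDP}}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\title{\bf HOW MANY ROUNDS OF LINEAR LIFTING IS THE POSITIVE SEMIDEFINITENESS CONSTRAINT WORTH}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, up to an additive error $\delta$, the positive semidefiniteness constraint on $n$ variables can be replaced by $n^{1-\Omega(\sqrt\delta)}$ rounds of the Sherali--Adams procedure. In particular, linear programs of size $\exp(n^{1-\Omega(\sqrt\delta)})$ approximate the maximum cut within $0.878\ldots-\delta$, and they come within $\delta$ of the standard semidefinite relaxation of every constraint satisfaction problem. The underlying matrix inequality is tight up to a constant factor. We also prove that $n^{o(1)}$ rounds do not improve the worst-case ratio of the basic linear relaxation of any such problem.
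\end{abstract}

\noindent{\bf Keywords:} Lift-and-project, Sherali--Adams hierarchy, semidefinite programming, maximum cut, constraint satisfaction

\noindent{\bf AMS Subject Classification:} 90C22, 90C27, 68W25

\section{Introduction}

Lov\'asz and Schrijver (1991) introduced two lifting procedures for 0-1 programs, $N$ and $N_+$, which differ in a positive semidefiniteness constraint. Goemans and Tun\c{c}el (2001) asked when this constraint helps, particularly when the lifting is repeated. We take up a quantitative form of their question: how many rounds of a purely linear procedure does it take to replace the constraint?

The standard test case is the maximum cut problem on $n$ vertices. One semidefinite constraint gives the approximation ratio $\alpha_{GW}=0.878\ldots$ of Goemans and Williamson (1995). The procedure $N$ needs $\Omega(n)$ rounds to reach any fixed ratio above $1/2$ (Schoenebeck, Trevisan and Tulsiani (2007)). The stronger linear procedure of Sherali and Adams (1990) needs $n^{\Omega(1)}$ rounds (Charikar, Makarychev and Makarychev (2009)), and an arbitrary linear relaxation needs size $\exp(n^{\Omega(1)})$ (Kothari, Meka and Raghavendra (2017)). Building on work of O'Donnell and Schramm (2019), Hopkins, Schramm and Trevisan (2020) showed that $n^\alpha$ Sherali--Adams rounds exceed $1/2$ by a small constant depending on $\alpha$. To our knowledge, no linear relaxation of subexponential size was known to come close to $\alpha_{GW}$.

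We show that $n^{1-\eps}$ rounds achieve the ratio $\alpha_{GW}-O(\eps^2)$. This follows from a fact about matrices. If a symmetric $n\times n$ matrix has unit diagonal and all its principal submatrices of order $n^{1-\eps}$ are positive semidefinite, then changing each entry by $O(\eps^2)$ makes the whole matrix positive semidefinite. We prove that the order $\eps^2$ is best possible.

The same fact applies to every constraint satisfaction problem: on each instance, $n^{1-\eps}$ rounds give a bound at most $O(\eps^2)$ above the semidefinite one. Under the Unique Games Conjecture, no polynomial-time algorithm has a better worst-case guarantee than that semidefinite relaxation (Raghavendra (2008)). In the other direction, we show that every integrality gap of the basic linear relaxation survives $n^{\Omega(1)}$ rounds. For general constraint satisfaction problems, Ghosh and Tulsiani (2018) had obtained $\Omega(\log n/\log\log n)$ rounds.

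Section \ref{sec:def} contains the definitions. Section \ref{sec:up} proves the matrix inequality and the resulting upper bounds on the number of rounds. Section \ref{sec:low} proves the lower bounds, with two estimates deferred to the Appendix. Section \ref{sec:gen} puts the two sides together.

\section{The Sherali--Adams procedure and local positive semidefiniteness}\label{sec:def}

For matrices, $\langle A,B\rangle=\mathrm{Tr}(A^TB)$, $\|A\|_1=\sum_{i,j}|A_{ij}|$ and $\|A\|_\infty=\max_{i,j}|A_{ij}|$. The symbol $\|\cdot\|$ stands for the Euclidean norm of a vector or the operator norm of a matrix. For a polynomial $p$, $\|p\|_1$ is the sum of the absolute values of its coefficients. We write $\log$ for the binary logarithm, and round down non-integral numbers of rounds.

\begin{definition}[Sherali and Adams (1990)]
Let $x_1,\ldots,x_n$ be variables over a set of size $q$. A $k$-round solution is a family of probability distributions $\mu_S$ on the assignments to $(x_i)_{i\in S}$, one for each $|S|\le k$, such that $\mu_S$ is the marginal of $\mu_{S'}$ whenever $S\subseteq S'$.
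\end{definition}

These solutions are described by a linear program of size $(qn)^{O(k)}$.

A \emph{constraint satisfaction problem} is given by a finite family of functions $f:\{1,\ldots,q\}^d\to[0,1]$, none identically zero, where $q,d\ge2$. An instance $I$ is a list of constraints with nonnegative weights summing to one. Each constraint applies a function of the family to $d$ distinct variables. We maximize the weighted sum of the constraints, and consider four values.
\begin{itemize}
\item $\OPT(I)$ is the maximum over assignments.
\item $\LP(I)$ is the maximum over choices of one distribution for each constraint and one for each variable, with matching marginals.
\item $\SA_k(I)$, for $k\ge d$, is the maximum over $k$-round solutions.
\item $\SDP(I)$ is the maximum over $d$-round solutions in which the covariance matrix of the $qn$ indicators of the events $x_i=a$ is positive semidefinite.
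\end{itemize}
The last relaxation is at least as tight as that of Raghavendra (2008). Let
\[
\cE_n:=\{Y\in\mathbb R^{n\times n}:\ Y\succeq0,\ Y_{ii}=1\text{ for all }i\}.
\]
For the maximum cut problem with edge weights $w_{ij}$, the value $\SDP$ is the maximum of $\sum_{ij\in E}w_{ij}(1-Y_{ij})/2$ over $Y\in\cE_n$.

\begin{theorem}[Goemans and Williamson (1995)]\label{thm:gw}
For the maximum cut problem, $\OPT\ge\alpha_{GW}\,\SDP$.
\end{theorem}

\begin{definition}
A symmetric matrix is $k$-locally positive semidefinite if its principal submatrices of order at most $k$ are positive semidefinite. Let $\cE_{n,k}$ be the set of such $n\times n$ matrices with unit diagonal, and let
\[
\delta(n,k):=\max_{X\in\cE_{n,k}}\ \min_{Y\in\cE_n}\|X-Y\|_\infty .
\]
\end{definition}

Take a $k$-round solution and any list of functions of single variables. Their second moment matrix and their covariance matrix are $k$-locally positive semidefinite.

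There is a converse, used by Charikar et al.\ (2009). A matrix $X\in\cE_{n,k}$ defines a centered Gaussian vector $(g_i)_{i\in S}$ for every $|S|\le k$, and these laws are consistent. Letting each variable be a fixed function of one $g_i$ therefore gives a $k$-round solution.

The choice of norm in $\delta(n,k)$ matters. The matrix of $\cE_{n,k}$ with off-diagonal entries $-1/(k-1)$ has the eigenvalue $-(n-k)/(k-1)$, so in the spectral sense local positive semidefiniteness is a poor approximation unless $k=\Omega(n)$. See Blekherman, Dey, Molinaro and Sun (2022) and Song and Parrilo (2023) for results in other norms.

\section{Upper bounds on the number of rounds}\label{sec:up}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $2\le k\le n$,
\[
\delta(n,k)\le C\left(\frac{\log(2n/k)}{\log n}\right)^2 .
\]
\end{theorem}

We start with two lemmas. The first is Maurey's sampling argument. The second is a linear-algebraic form of the conditioning used by Barak, Raghavendra and Steurer (2011) and Guruswami and Sinop (2011). Throughout this section, $m:=\lfloor k/2\rfloor$.

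\begin{lemma}\label{lem:sample}
If $X$ is $(m+1)$-locally positive semidefinite and $X_{ii}\le1$ for all $i$, then $v^TXv\ge-\|v\|_1^2/m$ for every vector $v$.
\end{lemma}

\begin{proof}
Assume $\|v\|_1=1$. Let $u$ be the sum of $m+1$ independent random vectors, each equal to $\mathrm{sign}(v_i)e_i$ with probability $|v_i|$. Then
\[
0\le\mathbb E\,u^TXu\le(m+1)+(m+1)m\,v^TXv.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:schur}
Let $X\in\cE_{n,k}$ and let $\pi$ be a probability vector. Then $X=X^0+X'$, where $X^0\succeq0$, $X'$ is $(m+1)$-locally positive semidefinite, and $\sum_{i,j}\pi_i\pi_j(X'_{ij})^2\le1/m$.
\end{lemma}

\begin{proof}
Start with $X'=X$. While the inequality fails, choose $i$ with $\sum_j\pi_j(X'_{ij})^2>1/m$. Then $0<X'_{ii}\le1$, and we replace $X'$ by the Schur complement $X'-X'e_ie_i^TX'/X'_{ii}$. This subtracts a positive semidefinite matrix and lowers the order of local positive semidefiniteness by at most one. It lowers $\sum_j\pi_jX'_{jj}$, which starts at 1, by more than $1/m$. The diagonal remains nonnegative during the first $m$ steps, so there are at most $m-1$ steps.
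\end{proof}

Now let $M\succeq0$ with $\|M\|_1=1$. We wish to estimate $\langle M,X\rangle$, and may discard the indices of zero rows of $M$. Put
\[
\pi_i:=\sum_j|M_{ij}|,\qquad \Pi:=\mathrm{Diag}(\pi),\qquad T:=\Pi^{-1}M .
\]
The rows of $T$ have $\ell_1$-norm one, and $T$ is similar to $\hat T:=\Pi^{-1/2}M\Pi^{-1/2}\succeq0$. So its eigenvalues lie in $[0,\lambda]$, where $\lambda\le1$ is the largest one. With $X'$ from Lemma \ref{lem:schur}, define a linear functional on polynomials in one variable $z$ by
\[
\cL(p):=\langle\Pi\,p(T),X'\rangle .
\]
Note that $0\le\cL(1)\le1$ and $\cL(z)=\langle M,X'\rangle$.

\begin{lemma}\label{lem:L}
For every real polynomial $p$,
\[
\cL(p^2)\ge-\frac{\|p\|_1^2}{m}\qquad\text{and}\qquad \cL(p)\le\sqrt{\frac nm}\ \max_{[0,\lambda]}|p| .
\]
\end{lemma}

\begin{proof}
Since $\Pi T$ is symmetric, $\Pi p(T)^2=p(T)^T\Pi p(T)$. Hence $\cL(p^2)=\sum_i\pi_i\,v_i^TX'v_i$, where $v_i$ is the $i$th row of $p(T)$. We have $\|v_i\|_1\le\|p\|_1$, so Lemma \ref{lem:sample} gives the first inequality.

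For the second, write $\cL(p)=\langle p(\hat T),\Pi^{1/2}X'\Pi^{1/2}\rangle$. The Frobenius norms of these two matrices are at most $\sqrt n\max_{[0,\lambda]}|p|$ and $1/\sqrt m$.
\end{proof}

By the first inequality, $\cL$ behaves like a measure on polynomials of degree up to a constant times $\log k$. By the second, this measure has little mass to the left of zero, where Chebyshev polynomials grow quickly. Playing correlations along walks against a global bound on correlations is the strategy of O'Donnell and Schramm (2019) and Hopkins et al.\ (2020). Here we apply it to an arbitrary semidefinite certificate $M$, with no assumption on its spectrum and no graph decomposition. The argument was also suggested by the theorem of Cowling, Haagerup and Howe (1988) on almost square-integrable positive definite functions.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $s:=\log(2n/k)/\log n$. Since $\delta(n,k)\le1$, we may assume that $s$ is smaller than a suitable absolute constant. In particular, $n$ is large and $k\ge\sqrt n$. Let $C_j$ be the $j$th Chebyshev polynomial of the first kind, and put
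\[
h:=\left\lfloor\frac{\ln m}8\right\rfloor,\qquad \theta:=\frac{\ln(4n/m)}{4h},\qquad
\beta:=\frac1{C_{2h}'(\cosh\theta)}=\frac{\sinh\theta}{2h\sinh(2h\theta)} .
\]
Both $\theta$ and $1/h$ are $O(s)$, so $\theta\le1$. From $\sinh(2h\theta)\ge\frac12\sqrt{n/m}$ we get $\beta\sqrt{n/m}\le2\theta/h$.

For every real $w$,
\[
2C_h(w)^2=C_{2h}(w)+1\ge(w-\cosh\theta)/\beta .
\]
This is trivial for $w\le\cosh\theta$, and otherwise follows from the convexity of $C_{2h}$ on $[1,\infty)$. Substituting $w=1-2z$, we see that
\[
\Phi(z):=z+\sinh^2(\theta/2)+\beta\,C_h(1-2z)^2
\]
is nonnegative on the real line. Thus $\Phi=p_1^2+p_2^2$ with $p_1,p_2$ of degree at most $h$. On $[0,1]$ we have $p_i^2\le\Phi\le3$.

The three-term recurrence gives $\|C_j(1-2z)\|_1\le7^j$. The coefficients of $p_i$ in the basis $C_j(1-2z)$ are at most $2\sqrt3$ in absolute value. Therefore $\|p_i\|_1^2\le27\cdot49^h\le27\sqrt m$. By Lemma \ref{lem:L},
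\[
-\frac{54}{\sqrt m}\le\cL(\Phi)\le\langle M,X'\rangle+\sinh^2(\theta/2)+\frac{2\theta}h .
\]
As $\langle M,X^0\rangle\ge0$, we have shown that $\langle M,X\rangle\ge-\delta_0\|M\|_1$ for all $M\succeq0$, where $\delta_0=O(s^2)$.

By the separation theorem, some $Y\succeq0$ satisfies $\|X-Y\|_\infty\le\delta_0$. Divide $Y$ by $1+\delta_0$ and raise its diagonal entries to one. The result lies in $\cE_n$, within $2\delta_0$ of $X$.
\end{proof}

Rescaling rows and columns removes the assumption on the diagonal.

\begin{corollary}\label{cor:scale}
If $X$ is $k$-locally positive semidefinite of order $n$, then there is $Y\succeq0$ with the same diagonal and with $|X_{ij}-Y_{ij}|\le\delta(n,k)\sqrt{X_{ii}X_{jj}}$ for all $i,j$.
\end{corollary}

For a 0-1 program, the matrix that $N_+$ requires to be positive semidefinite is the moment matrix of $1,x_1,\ldots,x_n$. Apply the corollary to the covariance matrix. It shows that after $k$ Sherali--Adams rounds, whatever the linear constraints are, the moment matrix is entrywise within $\delta(n,k)/4$ of a positive semidefinite matrix with the same diagonal and the same zeroth row.

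\subsection{Example 1: Maximum cut}

\begin{theorem}\label{thm:cut}
For every weighted graph on $n$ vertices and every $2\le k\le n$,
\[
\SA_k\le\SDP+\tfrac12\delta(n,k)\qquad\text{and}\qquad \OPT\ge\big(\alpha_{GW}-\delta(n,k)\big)\,\SA_k .
\]
Hence, for fixed $\delta>0$ and large $n$, a linear relaxation of size $\exp(n^{1-\Omega(\sqrt\delta)})$ has ratio $\alpha_{GW}-\delta$.
\end{theorem}

\begin{proof}
Let the variables take the values $\pm1$. The second moment matrix $X$ of a $k$-round solution lies in $\cE_{n,k}$, and the value of the solution is $\sum w_{ij}(1-X_{ij})/2$. This gives the first inequality. The second follows from Theorem \ref{thm:gw} and $\SA_k\ge1/2$. The last assertion follows from Theorem \ref{thm:main}.
\end{proof}

Theorem \ref{thm:cut} says nothing about $n^\alpha$ rounds when $\alpha$ is small. In that range, Lemma \ref{lem:L} gives the theorem of Hopkins et al.\ (2020) with an advantage linear in $\alpha$.

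\begin{theorem}
There is an absolute constant $c>0$ such that, for $0<\alpha<1$ and $n$ large in terms of $\alpha$, every weighted graph on $n$ vertices has $\OPT\ge(\frac12+c\alpha)\,\SA_{n^\alpha}$.
\end{theorem}

\begin{proof}
Consider a graph on at most $n$ vertices with total weight one, and let $M$ be one quarter of its Laplacian. Then $\|M\|_1=1$, the objective is $\langle M,X\rangle$, and $\lambda\ge1/2$. We claim that for $k=n^\alpha$, uniformly over all such graphs,
\begin{equation}\label{eq:power}
\langle M,X\rangle\le\lambda^{\alpha/3}+o(1).
\end{equation}
Assume $\lambda<1$. Put $a:=\lambda^{\alpha/3}$ and $u:=z/a$, and let $h$ be a power of two with $n\le\lambda^{-2h}\le n^2$. Apply Lemma \ref{lem:L} to the identity
\[
u-1=\frac{u^{2h}-1}{2h}-\sum_{j=1,2,4,\ldots,h}\frac{(u^j-1)^2}{2j}.
\]
We get
\[
\cL(u-1)\le\sqrt n\,(\lambda/a)^{2h}+4a^{-2h}/m\le n^{-1/6}+4n^{2\alpha/3}/m=o(1).
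\]
Thus $\langle M,X'\rangle\le a\cL(1)+o(1)$. Also $M\preceq a\Pi$, so $\langle M,X^0\rangle\le a(1-\cL(1))$. This proves (\ref{eq:power}).

Trevisan (2012) proved the following for an absolute constant $\gamma>0$. If $\lambda\ge1-\gamma$, there are disjoint vertex sets $V_1,V_2$ such that the edges meeting $V_1\cup V_2$ have positive weight, at least $4/5$ of which lies between $V_1$ and $V_2$. Remove such sets repeatedly, until the remaining graph has no edges or has $\lambda<1-\gamma$. If its weight is $t$, then $\OPT\ge\frac45(1-t)+\frac t2$. By (\ref{eq:power}), $\SA_k\le(1-t)+t(1-\gamma\alpha/3+o(1))$. The theorem follows.
\end{proof}

\subsection{Example 2: Constraint satisfaction}

\begin{theorem}\label{thm:csp}
For every instance $I$ with $n$ variables and every $d\le k\le n$,
\[
\SA_k(I)\le\SDP(I)+d^2q^4\,\delta\big((q-1)n,k\big).
\]
In particular, $\SA_{n^{1-\eps}}(I)\le\SDP(I)+O(d^2q^4\eps^2)$ for large $n$.
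\end{theorem}

\begin{proof}
We absorb the error by mixing with the uniform distribution, as in Raghavendra and Steurer (2009). Write $\delta:=\delta((q-1)n,k)$ and $\eta:=d^2q^4\delta$, and assume $\eta\le1$. Let $1,\chi_1,\ldots,\chi_{q-1}$ be orthonormal functions on $\{1,\ldots,q\}$ for the uniform measure. Then $|\chi_a|\le\sqrt q$.

Given a $k$-round solution $\mu$, let $v$ and $Z$ be the mean vector and covariance matrix of the functions $\chi_a(x_i)$. By Corollary \ref{cor:scale}, $Z+W\succeq0$ for some $W$ with $\|W\|_\infty\le q\delta$. For $|S|\le d$, set
\[
\mu'_S(x):=(1-\eta)\mu_S(x)+q^{-|S|}\Big(\eta+(1-\eta)\sum_{\substack{i,j\in S\\ i<j}}\sum_{a,b}W_{ia,jb}\,\chi_a(x_i)\chi_b(x_j)\Big).
\]
The double sum is at most $\eta$ in absolute value, and each $\chi_a$ has mean zero. So $\mu'$ is a $d$-round solution with $\mu'_S\ge(1-\eta)\mu_S$. Its value is at least that of $\mu$ minus $\eta$. Its covariance matrix is
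\[
(1-\eta)(Z+W)+\eta(1-\eta)vv^T+\eta I-(1-\eta)W_0,
\]
where $W_0$ consists of the $n$ diagonal blocks of $W$. This matrix is positive semidefinite because $\|W_0\|\le q^2\delta\le\eta$.
\end{proof}

\section{Lower bounds on the number of rounds}\label{sec:low}

We now show that Theorem \ref{thm:main} is tight. Here $\eps$ is fixed and $n$ tends to infinity. Implied constants may depend on the fixed parameters unless they are called absolute.

\begin{theorem}\label{thm:tight}
There is an absolute constant $c>0$ with the following property. For $0<\eps<1$ and all large $n$, there are $X\in\cE_{n,n^{1-\eps}}$ and $M\succeq0$ with $\|M\|_1=1$ and $\langle M,X\rangle\le-c\eps^2$. Consequently, $\delta(n,n^{1-\eps})\ge c\eps^2$.
\end{theorem}

The matrix $X$ is a weighted count of walks in a random graph. Kernels on locally sparse graphs, and their analysis through long paths, go back to Arora, Bollob\'as, Lov\'asz and Tourlakis (2006) and Charikar et al.\ (2009). To reach the order $n^{1-\eps}$ we need walks longer than the diameter of the graph, and we must control the cancellation among them.

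A \emph{walk} will always mean a non-backtracking walk. A \emph{labeling} of a graph $H$ gives each directed edge $uv$ an orthogonal matrix $\sigma_{uv}=\sigma_{vu}^T$ of a fixed order. When the order is one, the labels are signs. Let $A_r^H$ be the symmetric matrix whose $(u,v)$ block is the sum, over walks of length $r$ from $u$ to $v$, of the product of their labels. Let $D^H$ be the diagonal matrix of degrees, and put
\[
Q^H(\rho):=\rho^{-1}I+\rho(D^H-I)-A_1^H .
\]
The next lemma rests on a standard identity for the Ihara zeta function; see Bass (1992).

\begin{lemma}\label{lem:ihara}
If $0<\rho<1$ is smaller than the radius of convergence of $\sum_rz^rA^H_r$, then $Q^H(\rho)\succ0$ and
\[
Q^H(\rho)^{-1}=\frac{\rho}{1-\rho^2}\sum_{r\ge0}\rho^rA_r^H .
\]
\end{lemma}

\begin{proof}
Omitting superscripts, $A_2=A_1^2-D$ and $A_{r+1}=A_1A_r-(D-I)A_{r-1}$ for $r\ge2$. Hence $zQ(z)\sum_rz^rA_r=(1-z^2)I$. So the symmetric matrix $\sum_rz^rA_r$ is invertible and continuous on $[0,\rho]$. It equals $I$ at $z=0$, and thus stays positive definite.
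\end{proof}

\begin{definition}
A graph is $b$-sparse if it has no cycle of length at most $6b$ and each of its subgraphs satisfies $|E|\le(1+\frac1{6b})|V|$. A subgraph $H$ of $G$ is closed if it contains every walk in $G$ of length at most $2b$ with both ends in $V(H)$.
\end{definition}

A \emph{random $N$-lift} of a simple graph $G_0$ replaces each vertex by $N$ copies and each edge by an independent, uniformly random perfect matching.

\begin{lemma}\label{lem:lift}
For every $G_0$ there is $c_0\in(0,1/2]$ such that the following holds for $0<\eps<1$. Let $n:=N|V(G_0)|$ and $b:=\lfloor c_0\eps\log n\rfloor$. Obtain $G$ from a random $N$-lift by deleting all edges on cycles of length at most $6b$. With probability $1-o(1)$,
\begin{itemize}
\item[(i)] only $o(n)$ edges are deleted;
\item[(ii)] every subgraph of $G$ with at most $n^{1-\eps/2}$ vertices is $b$-sparse;
\item[(iii)] every set of $k\le n^{1-\eps}$ vertices lies in a closed subgraph with at most $5bk$ vertices.
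\end{itemize}
\end{lemma}

\begin{proof}
Let $\Delta\ge2$ bound the degrees. The expected number of cycles of length $j\le6b$ is $O(\Delta^j)$, which gives (i) for small $c_0$.

For $v\le n^{1-\eps/2}$ and $v<e\le\Delta v$, the probability that some $v$ vertices span at least $e$ edges is at most
\[
\binom nv2^{\Delta v}(2v/N)^e\le C_0^v(v/n)^{e-v},
\]
where $C_0$ depends only on $G_0$. For $e-v=\lfloor v/6b\rfloor+1$, this is at most $n^{-\eps/4}\big(C_02^{-1/(24c_0)}\big)^v$. Summing over $v$ gives (ii) for small $c_0$.

For (iii), start from the $k$ vertices and keep adding a walk that violates closedness. Each step adds fewer than $2b$ vertices. It also raises $|E|-|V|$ by at least one: every new vertex is reached by a new edge, and the edge leaving the last new vertex (or any new edge, if there is no new vertex) is an additional one. After $j\le2k$ steps, (ii) gives $j-k\le(k+2bj)/(6b)$, so $j\le7k/4$. The process therefore stops within $2k$ steps.
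\end{proof}

The following lemma is proved in the Appendix.

\begin{lemma}\label{lem:growth}
Let $H$ be $b$-sparse, with at most $h$ vertices and degrees at most $\Delta$. For $0<\rho<1$, put
\[
\Gamma:=\sum_{a\ge0}2^{1+a/b}\rho^a\min\{\Delta(\Delta-1)^a,\,h\}^{1/2}.
\]
If $8\rho^b\Gamma^2\le1$, then $\|A_r^H\|\le3\Gamma^4\rho^{-r}$ for every labeling and every $r\ge0$.
\end{lemma}

For Theorem \ref{thm:tight} we take $G_0=K_4$, so that $c_0$ is absolute, and set
\[
\theta:=c_0\eps/300,\qquad L:=\lceil17\log n\rceil .
\]
Then $2^{-b/2}\le2n^{-150\theta}$. Given a subgraph $H$, let $F(H)$ be the set of directed edges of $G$ that are not in $H$ and have their tail in $V(H)$. Write $\bar e$ for the reverse of $e$. Given signs on $G$, let $R_t^H$ be the symmetric matrix indexed by $F(H)$ whose $(e,f)$ entry is the signed count of walks in $G$ with $t+1$ edges, first edge $e$ and last edge $\bar f$. The proof of the next statement is also in the Appendix.

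\begin{proposition}\label{prop:signs}
For large $N$, there is a graph $G$ with the three properties of Lemma \ref{lem:lift} and a choice of signs such that
\begin{itemize}
\item[(i)] $\limsup_r\|A_r^G\|^{1/r}\le2^{1/2+\theta/17}$;
\item[(ii)] $\|R_t^H\|\le n^{3\theta}2^{(t-b)/2}$ for all $t\le L$ and all closed $H$ with at most $5bn^{1-\eps}$ vertices.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:tight}]
We may assume $n=4N$, since otherwise we can halve $\eps$, pad $X$ with an identity block and pad $M$ with zeros. Take $G$ from Proposition \ref{prop:signs}. Let
\[
\rho_\pm:=2^{-1/2\pm\theta},\qquad
\phi(r):=\frac{\rho_+^{r+1}}{1-\rho_+^2}-\frac{\rho_-^{r+1}}{1-\rho_-^2},\qquad
\tilde X:=\sum_{r=0}^L\phi(r)A_r^G ,
\]
and let $\Lambda(t):=\sqrt2\,(2^t+2^{-t})$. Then $0<\phi(r)\le2\rho_+^r$ and $\rho_\pm^{-1}+2\rho_\pm=\Lambda(\theta)$. The last identity implies $3\phi(1)=\Lambda(\theta)\phi(0)$.

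Let $H$ be closed, with at most $5bn^{1-\eps}$ vertices. Apply Lemma \ref{lem:growth} with $\Delta=3$, $h=n$ and $\rho=2^{-1/2+2\theta}$. Splitting the sum at $a=\log n$ gives $\Gamma=O(n^{3\theta}\log n)\le n^{4\theta}$. The hypothesis holds because $\rho^b\le2^{-b/4}$. We obtain
\begin{equation}\label{eq:decay}
\rho_+^r\|A_r^H\|\le3n^{16\theta}2^{-\theta r}.
\end{equation}
By Lemma \ref{lem:ihara}, both matrices
\[
Q^H(\rho_\pm)=\Lambda(\theta)I-A_1^H-\rho_\pm(3I-D^H)
\]
are positive definite. Since $Q^H(\rho_+)\preceq Q^H(\rho_-)$,
\[
X^H:=\sum_{r\ge0}\phi(r)A_r^H=Q^H(\rho_+)^{-1}-Q^H(\rho_-)^{-1}\succeq0 .
\]

We compare $X^H$ with the principal submatrix of $\tilde X$ on $V(H)$. By (\ref{eq:decay}), the terms of $X^H$ with $r>L$ have total norm $O(n^{-\theta})$. Next, split each walk that has its ends in $V(H)$, but is not contained in $H$, at its first and last edge outside $H$. On $V(H)$ this gives
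\[
A_r^G-A_r^H=\sum_{a+t+1+a'=r}A_a^H\,JR_t^HJ^T\,A_{a'}^H ,
\]
where $J$ maps each edge of $F(H)$ to its tail, so that $\|J\|^2\le3$. For $r\le L$, each summand multiplied by $\phi(r)$ has norm
\[
O\big(n^{32\theta}\,2^{\theta L}\,n^{3\theta}\,2^{-b/2}\big)=O(n^{-98\theta}).
\]
There are $O(L^3)$ summands in all. So the two matrices differ by $o(1)$ in operator norm, uniformly in $H$.

By Lemma \ref{lem:lift}(iii), adding $o(1)I$ to $\tilde X$ makes it $n^{1-\eps}$-locally positive semidefinite. A single vertex and a single edge are closed subgraphs. Hence $\tilde X_{uu}=\phi(0)+o(1)$ for each vertex, and $\tilde X_{uv}=\sigma_{uv}\phi(1)+o(1)$ for each edge. Rescaling the diagonal to one, we get $X\in\cE_{n,n^{1-\eps}}$ with
\[
\langle A_1^G,X\rangle=3n\,\phi(1)/\phi(0)+o(n)=\Lambda(\theta)\,n+o(n).
\]

Finally, let $M:=\Lambda(\theta/2)I-A_1^G$. By Proposition \ref{prop:signs}(i) and Lemma \ref{lem:ihara}, $M\succeq Q^G(2^{-1/2-\theta/2})\succ0$. We have $\|M\|_1\le6n$ and
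\[
\langle M,X\rangle=\big(\Lambda(\theta/2)-\Lambda(\theta)+o(1)\big)n\le-\theta^2n/3 .
\]
It remains to divide $M$ by $\|M\|_1$.
\end{proof}

\subsection{Example 1, continued}

Up to a logarithmic factor, the additive error in Theorem \ref{thm:cut} does occur.

\begin{corollary}\label{cor:cutlow}
There is an absolute constant $c>0$ such that, for $0<\eps<1$, there are weighted graphs with arbitrarily large numbers $n$ of vertices and
\[
\SA_{n^{1-\eps}}\ge\SDP+\frac{c\,\eps^2}{\log(2/\eps)} .
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:tight} with $\eps/2$. We get $X$ and $M$ of order $n_0$ with $\langle M,X\rangle\le-\gamma$, where $\gamma$ is an absolute constant times $\eps^2$. Let $g$ be the local Gaussian vectors of $X$. Round each $g_u$ to the nearest number of the form $B\sum_{t=1}^\ell2^{-t}x_{u,t}$ with $x_{u,t}=\pm1$. If $B^2$ and $\ell$ are suitable absolute multiples of $\log(2/\gamma)$, the $L^2$ error is at most $\gamma/6$.

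Let $M':=M\otimes ww^T\succeq0$, where $w_t=2^{-t}$. Then $\|M'\|_1\le1$, and in the resulting solution $x^TM'x$ has expectation at most $-\gamma/(2B^2)$. Let $M'_+$ and $M'_-$ be the entrywise positive and negative parts of $M'$, and let $\Pi$ be the diagonal matrix of the row sums of $M'_++M'_-$. Put
\[
M'':=\begin{pmatrix}M'_++\Pi&M'_-+\Pi\\ M'_-+\Pi&M'_++\Pi\end{pmatrix}.
\]
This matrix is entrywise nonnegative, with $\|M''\|_1\le6$. It is positive semidefinite, since it acts as $M'$ on vectors $(v,-v)$ and as a diagonally dominant matrix on vectors $(v,v)$.

Use its off-diagonal entries, normalized, as edge weights on $n=2\ell n_0$ vertices. The variables $(x,-x)$ form a solution with $n_0^{1-\eps/2}\ge n^{1-\eps}$ rounds. Their second moment matrix $X''$ has $\langle M'',X''\rangle\le-\gamma/B^2$, whereas $\langle M'',Y\rangle\ge0$ on $\cE_n$. So the solution has value at least $\SDP+\gamma/(12B^2)$.
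\end{proof}

\subsection{Example 2, continued}

\begin{theorem}\label{thm:lp}
Let $I$ be an instance of a constraint satisfaction problem and let $\delta>0$. There is $\alpha>0$ such that, for all large $n$, the same problem has an instance $I'$ on $n$ variables with
\[
\OPT(I')\le\OPT(I)+\delta\qquad\text{and}\qquad \SA_{n^\alpha}(I')\ge\LP(I)-\delta .
\]
\end{theorem}

\begin{proof}
We encode a solution of the linear relaxation by permutations, and then proceed as Charikar et al.\ (2009) do for unique games.

Replace each constraint by $K$ copies that share its weight equally, and let $G_0$ be the bipartite incidence graph of variables and constraints. A random $N$-lift of $G_0$ is the incidence graph of a new instance, in which the weights are divided by $N$. For a fixed assignment, the expected value of this instance is the value of a product distribution on $I$, and so is at most $\OPT(I)$.

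Expose the matchings one edge at a time. By Azuma's inequality, a deviation of $\delta/2$ has probability at most $\exp(-c\,\delta^2KN/d)$, with $c>0$ absolute. For large $K$, a union bound over the assignments shows that the optimum is at most $\OPT(I)+\delta/2$ with probability $1-o(1)$. Now take $G$ as in Lemma \ref{lem:lift} with $\eps=1/2$. Form $I'$ by dropping the constraints that lost an edge and renormalizing. This changes values by $o(1)$.

Take a rational optimal solution $(\mu_u)_{u\in V(G_0)}$ of the linear relaxation, with common denominator $R$. For each node $u$, choose a map $\psi_u$ from $\{1,\ldots,R\}$ to the assignments of $u$ that sends the uniform distribution to $\mu_u$. The marginals match. So for each constraint $u$ and each of its variables $v$, there is a permutation $\tau_{uv}$ such that $\psi_u(j)$ gives $v$ the value $\psi_v(\tau_{uv}(j))$ for all $j$. The nodes and edges of $G$ inherit these maps, and we label the edges by the permutation matrices.

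Fix $\rho<1$ and put
\[
X:=(1-\rho)\,\mathrm{Id}+\sum_{r=0}^{2b}\rho^rA_r^G .
\]
If $H$ is closed, then $A_r^G$ and $A_r^H$ agree on $V(H)$ for $r\le2b$. Let $H$ have at most $5bk$ nodes, and apply Lemma \ref{lem:growth} with $\sqrt\rho$ in place of $\rho$. Then $\Gamma=O(\sqrt{bk})$. Since $b=\Omega(\log N)$, we have $\rho^{b/2}\Gamma^2=o(1)$ when $k$ is a sufficiently small power of $N$. Thus
\[
\sum_{r>2b}\rho^r\|A_r^H\|=O(\rho^b\Gamma^4)=o(1).
\]
By Lemma \ref{lem:ihara}, $X$ is positive semidefinite on $V(H)$, and hence on any $k$ nodes.

So $X$ defines consistent Gaussian vectors $g_u\in\mathbb R^R$ on every set of $k$ nodes. Let $j_u$ be the index of the largest coordinate of $g_u$. Giving each variable $v$ the value $\psi_v(j_v)$ defines a $k$-round solution.

As $G$ has no short cycles, each $g_u$ has covariance $(2-\rho)\,\mathrm{Id}$, so $j_u$ is uniform. Along an edge, the coordinates matched by $\tau_{uv}$ form independent pairs with correlation $\rho/(2-\rho)$. Choose $\rho$ so close to one that $j_v\ne\tau_{uv}(j_u)$ has probability at most $\delta/(2d)$. Then, with probability at least $1-\delta/2$, constraint $u$ receives the assignment $\psi_u(j_u)$, whose law is $\mu_u$. Adding unused variables covers all large $n$.
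\end{proof}

\section{The strength of the semidefinite constraint}\label{sec:gen}

Fix a constraint satisfaction problem. Let $\beta_{\LP}$ and $\beta_{\SDP}$ be the infima of $\OPT/\LP$ and $\OPT/\SDP$ over its instances. For $0<\alpha<1$, let $\beta(\alpha)$ be the limit inferior, as $n\to\infty$, of the worst ratio $\OPT/\SA_{n^\alpha}$ on $n$ variables.

\begin{corollary}
For every constraint satisfaction problem,
\[
\lim_{\alpha\downarrow0}\beta(\alpha)=\beta_{\LP}\qquad\text{and}\qquad \beta(\alpha)\ge\beta_{\SDP}-O\big((1-\alpha)^2\big),
\]
where the implied constant depends only on the problem.
\end{corollary}

\begin{proof}
A random assignment shows that $\OPT$ is bounded below by a positive constant. Now use $\SA_k\le\LP$ together with Theorems \ref{thm:lp} and \ref{thm:csp}.
\end{proof}

Thus, whenever the semidefinite constraint improves the worst-case ratio, recovering any fixed fraction of the improvement strictly between zero and one takes between $n^{\Omega(1)}$ and $n^{1-\Omega(1)}$ linear rounds.

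Corollary \ref{cor:cutlow} compares the two relaxations instance by instance. It does not exclude that $\beta(\alpha)\ge\alpha_{GW}$ for the maximum cut problem and some fixed $\alpha<1$. We leave this question open.

\begin{center}{\bf References}\end{center}
{\parindent=0pt\parskip=3pt

Arora, S., B. Bollob\'as, L. Lov\'asz and I. Tourlakis (2006). Proving integrality gaps without knowing the linear program. {\em Theory Comput.} {\bf 2} 19--51.

Barak, B., P. Raghavendra and D. Steurer (2011). Rounding semidefinite programming hierarchies via global correlation. {\em Proc. 52nd FOCS}.

Bass, H. (1992). The Ihara--Selberg zeta function of a tree lattice. {\em Internat. J. Math.} {\bf 3} 717--797.

Blekherman, G., S. S. Dey, M. Molinaro and S. Sun (2022). Sparse PSD approximation of the PSD cone. {\em Math. Prog.} {\bf 191} 981--1004.

Bordenave, C. (2020). A new proof of Friedman's second eigenvalue theorem and its extension to random lifts. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 53} 1393--1439.

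Charikar, M., K. Makarychev and Y. Makarychev (2009). Integrality gaps for Sherali--Adams relaxations. {\em Proc. 41st STOC}.

Cowling, M., U. Haagerup and R. Howe (1988). Almost $L^2$ matrix coefficients. {\em J. Reine Angew. Math.} {\bf 387} 97--110.

Ghosh, M. and M. Tulsiani (2018). From weak to strong linear programming gaps for all constraint satisfaction problems. {\em Theory Comput.} {\bf 14}.

Goemans, M. X. and L. Tun\c{c}el (2001). When does the positive semidefiniteness constraint help in lifting procedures? {\em Math. Oper. Res.} {\bf 26} 796--815. arXiv:math/0006036.

Goemans, M. X. and D. P. Williamson (1995). Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. {\em J. ACM} {\bf 42} 1115--1145.

Guruswami, V. and A. K. Sinop (2011). Lasserre hierarchy, higher eigenvalues, and approximation schemes for graph partitioning and quadratic integer programming with PSD objectives. {\em Proc. 52nd FOCS}.

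Hopkins, S. B., T. Schramm and L. Trevisan (2020). Subexponential LPs approximate Max-Cut. {\em Proc. 61st FOCS}.

Kothari, P. K., R. Meka and P. Raghavendra (2017). Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. {\em Proc. 49th STOC}.

Lov\'asz, L. and A. Schrijver (1991). Cones of matrices and set-functions and 0-1 optimization. {\em SIAM J. Optim.} {\bf 1} 166--190.

O'Donnell, R. and T. Schramm (2019). Sherali--Adams strikes back. {\em Proc. 34th CCC}.

Raghavendra, P. (2008). Optimal algorithms and inapproximability results for every CSP? {\em Proc. 40th STOC}.

Raghavendra, P. and D. Steurer (2009). How to round any CSP. {\em Proc. 50th FOCS}.

Schoenebeck, G., L. Trevisan and M. Tulsiani (2007). Tight integrality gaps for Lov\'asz--Schrijver LP relaxations of vertex cover and max cut. {\em Proc. 39th STOC}.

Sherali, H. D. and W. P. Adams (1990). A hierarchy of relaxations between the continuous and convex hull representations for zero-one programming problems. {\em SIAM J. Discrete Math.} {\bf 3} 411--430.

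Song, D. and P. A. Parrilo (2023). On approximations of the PSD cone by a polynomial number of smaller-sized PSD cones. {\em Math. Prog.} {\bf 198}. arXiv:2105.02080.

Talagrand, M. (1995). Concentration of measure and isoperimetric inequalities in product spaces. {\em Publ. Math. IH\'ES} {\bf 81} 73--205.

Trevisan, L. (2012). Max Cut and the smallest eigenvalue. {\em SIAM J. Comput.} {\bf 41} 1769--1786.
\par}

\newpage
\section*{APPENDIX}
\renewcommand{\thesection}{A}
\setcounter{theorem}{0}

It remains to establish Lemma \ref{lem:growth} and Proposition \ref{prop:signs}.

\begin{proof}[Proof of Lemma \ref{lem:growth}]
An \emph{ear} is a path of length $2b$ whose interior vertices have degree two. Every $b$-sparse graph of minimum degree at least two has an ear. This is clear if some component is a cycle. Otherwise, suppressing the vertices of degree two leaves at most $3(|E|-|V|)\le|E|/(2b)$ edges, and one of them represents at least $2b$ original edges.

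We can therefore dismantle $H$ by repeatedly removing a vertex of degree at most one or the interior of an ear. In the first case, orient the removed edge, if any, away from the vertex. In the second, orient both halves of the ear away from its \emph{midpoint}. Midpoints have out-degree two, and all other vertices have out-degree at most one. A directed path leaving a midpoint follows the ear for $b$ steps. So at most $2^{1+a/b}$ directed paths of length $a$ start at any vertex.

Let $U_a(u,w)$ count the directed paths of length $a$ from $u$ to $w$, and let $V_a$ consist of the rows of $U_a$ indexed by midpoints. The column sums of $U_a$ are at most $\Delta(\Delta-1)^a$, and also at most $2^{1+a/b}h$. The column sums of $V_{a+b}$ are at most $2^{2+a/b}h$. They are also at most $\Delta(\Delta-1)^a$, because a path of length $a+b$ from a midpoint is determined by its last $a+1$ edges. The squared norm of a nonnegative matrix is at most the product of its largest row sum and its largest column sum. Hence
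\[
U:=\sum_{a\ge0}\rho^aU_a,\qquad V:=\sum_{a\ge0}\rho^aV_a,\qquad V':=\sum_{a\ge b}\rho^aV_a
\]
satisfy $\|V\|\le\|U\|\le\Gamma$ and $\|V'\|\le2\rho^b\Gamma$. In particular, $K:=VV'^T+V'V^T$ has norm at most $1/2$.

Cut a walk wherever a step against the orientation is followed by a step along it. Since the walk does not backtrack, this happens only at midpoints. Each piece is a directed path followed by the reverse of a directed path. In a piece between two cuts, both paths are nonempty, and one of them has length at least $b$. Otherwise they would meet in the interior of one half of an ear, and the walk would backtrack there.

Let $W_r$ be the matrix that counts the walks of length $r$ in $H$. We have shown that, entrywise,
\[
\rho^rW_r\le UU^T+UV^T\Big(\sum_{j\ge0}K^j\Big)VU^T .
\]
The right side has norm at most $3\Gamma^4$, and $\|A_r^H\|\le\|W_r\|$.
\end{proof}

From now on, $G$ comes from a random lift of $K_4$, and its edges have independent uniform signs $\sigma$. Let $B$ be indexed by the directed edges of $G$, with $B_{fe}=\sigma_f/\sqrt2$ if $(e,f)$ is a walk and $B_{fe}=0$ otherwise. Let $P_{fe}:=B_{fe}^2$. The rows of $P$ sum to at most one. Call $\sigma$ \emph{good} if, for all $0\le t\le L$ and all $e,f$,
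\begin{equation}\label{eq:good}
\|B^t\|\le n^\theta\qquad\text{and}\qquad\big((B^t)_{fe}\big)^2\le n^\theta\big((P^t)_{fe}+1/n\big).
\end{equation}
We verify these bounds by the moment method for non-backtracking walks; compare Bordenave (2020).

\begin{lemma}\label{lem:good}
For large $N$, there is a graph $G$ with the three properties of Lemma \ref{lem:lift} on which $\sigma$ is good with probability at least $0.9$.
\end{lemma}

\begin{proof}
Fix an integer $p\ge3/\theta$. Expectations are over both $G$ and $\sigma$, restricted to the event that $G$ has the three properties. We expand the two quantities
\[
\mathrm{Tr}\big[(B^t(B^t)^T)^p\big]\qquad\text{and}\qquad\sum_{e,f}\big(2^{t/2}(B^t)_{fe}\big)^{2p}
\]
as sums over $2p$-tuples of walks with $t+1$ edges. In both cases the union $U$ of a tuple is a connected, $b$-sparse graph with $O(\log n)$ edges. Let $m$ be its number of edges and $x:=m-|V(U)|+1$ its cycle rank. Sparsity gives $x=O(1)$.

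As $U$ has at most $4p$ leaves, it has $O(1)$ vertices of degree other than two. So there are $(\log n)^{O(1)}$ possible isomorphism types. Because $U$ has no short cycles, a walk in $U$ is determined by every $b$th vertex and its ends. So each type carries $(\log n)^{O(1)}$ tuples. There are $O(2^m)$ locally injective homomorphisms from $U$ to $K_4$, so the expected number of embeddings of $U$ in the lift is $O(2^mn^{1-x})$.

A tuple contributes only if each sign occurs an even number of times. In the first expansion this forces $m\le pt+p$. The expected trace is therefore at most $n(\log n)^{O(1)}$.

In the second expansion it forces $m\le pt+1$. Here all the walks have the same ends. Each walk after the first that brings a new edge increases the cycle rank, as in the proof of Lemma \ref{lem:lift}(iii). So we also have $m\le(1+x)(t+1)$. Use the latter bound if $1+x\le p$, and the former otherwise. In either case,
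\[
2^mn^{1-x}=O\big(n^2\max\{1,2^t/n\}^p\big).
\]

By Markov's inequality, with probability $1-o(1)$ we have
\[
\|B^t\|\le n^\theta\qquad\text{and}\qquad \big((B^t)_{fe}\big)^2\le n^\theta\max\{2^{-t},1/n\}
\]
for all $t\le L$ and all $e,f$. If $(B^t)_{fe}\ne0$, then $(P^t)_{fe}\ge2^{-t}$. So (\ref{eq:good}) holds, and averaging gives the required $G$.
\end{proof}

Fix this graph $G$. Call a set $F$ of directed edges \emph{spread} if $|F|\le2^{-b}n$ and the walks of lengths $1,\ldots,b$ with first edge in $F$ end at pairwise distinct vertices.

We use the convex distance inequality of Talagrand (1995) in the following form. Let $\mathcal F$ have probability at least $1/2$ in a product space. Then, with probability at least $1-2e^{-u^2/4}$, the random point $\sigma$ has this property: for every vector $a\ge0$ there is $\sigma'\in\mathcal F$ with $\sum_{i:\sigma_i\ne\sigma'_i}a_i\le u\|a\|$.

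\begin{lemma}\label{lem:flat}
There is a good $\sigma$ such that
\[
|y'^TB^ty|\le n^\theta2^{-b/2}\Big(\|y'\|_1+3Ln^\theta\log n\,\|y\|\,\|y'\|\Big)
\]
for all $b\le t\le L$, all real vectors $y'$, and all $\{0,\pm1\}$-vectors $y$ with spread support.
\end{lemma}

\begin{proof}
Fix $y\ne0$ with spread support $F$. Let $\mathcal F$ be the set of good signs for which $\|B^ty\|_\infty\le n^\theta2^{-b/2}$ for all $b\le t\le L$. We first show that $\mathcal F$ has probability at least $1/2$.

Given $g\in\{\pm1\}^{V(G)}$, \emph{switching} by $g$ replaces $\sigma_{uv}$ by $g_ug_v\sigma_{uv}$. It multiplies $(B^t)_{fe}$ by the values of $g$ at the heads of $e$ and $f$. It therefore preserves goodness, and it also preserves the distribution of $\sigma$. Since $F$ is spread, all entries of $P^t1_F$ are at most $2^{1-b}$ for $t=b-1$, and hence for all larger $t$. For good $\sigma$ and $b\le t\le L$, (\ref{eq:good}) then gives
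\[
\sum_{e\in F}\big((B^t)_{fe}\big)^2\le3n^\theta2^{-b}.
\]
The edges of $F$ have distinct heads. So after a uniformly random switching, Hoeffding's inequality shows that $|(B^ty)_f|>n^\theta2^{-b/2}$ with probability at most $2\exp(-n^\theta/6)$. A union bound over $t$ and $f$ proves the assertion about $\mathcal F$.

Let $\mathcal T$ be the set of edges in positions $2,\ldots,b$ of walks with first edge in $F$. These edges form disjoint trees rooted at the heads of $F$. Switchings with $g=1$ at the roots preserve $\mathcal F$, and they act transitively on the signs of $\mathcal T$. So $\mathcal F$ has probability at least $1/2$ conditionally on any choice of those signs.

Apply Talagrand's inequality to the remaining signs, with $u=\|y\|\log n$. It fails with probability at most $2\exp(-|F|\log^2n/4)$, and there are at most $(6n)^{|F|}$ vectors $y$ with a support of this size. Hence some good $\sigma$ has Talagrand's property for every $y$.

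For this $\sigma$ and a given $y'$, put
\[
a_f:=\sum_{j=0}^{L-1}|(y'^TB^j)_f| ,
\]
so that $\|a\|\le Ln^\theta\|y'\|$. Give each undirected edge the weight $a_f+a_{\bar f}$. We obtain $\sigma'\in\mathcal F$ that agrees with $\sigma$ on $\mathcal T$ and satisfies
\[
\sum_{f:\,\sigma_f\ne\sigma'_f}a_f\le\sqrt2\,u\,\|a\| .
\]
Let $B'$ be the matrix of $\sigma'$, and let $\Sigma:=\mathrm{Diag}(\sigma_f\sigma'_f-1)$. Then $B-B'=\Sigma B'$, and
\[
B^ty=B'^ty+\sum_{j=1}^tB^{t-j}\,\Sigma\,B'^jy .
\]
For $1\le j<b$, the vector $B'^jy$ is supported on $\mathcal T$, so the term vanishes. For $j\ge b$, its entries are at most $n^\theta2^{-b/2}$ in absolute value. Therefore
\[
|y'^TB^ty|\le n^\theta2^{-b/2}\big(\|y'\|_1+2\sqrt2\,u\|a\|\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:signs}]
Take $\sigma$ from Lemma \ref{lem:flat}. The spectral radius of $B$ is at most $\|B^L\|^{1/L}\le2^{\theta/17}$, and $\|A_r^G\|\le3\cdot2^{(r-1)/2}\|B^{r-1}\|$. This gives (i).

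Let $H$ be as in (ii). We check that $F(H)$ is spread. Its size is at most $15bn^{1-\eps}\le2^{-b}n$. Suppose that two distinct walks of length at most $b$, with first edges in $F(H)$, end at the same vertex. Cancel their longest common final segment and join what remains. The result is a walk of length at most $2b$ with both ends in $V(H)$ and an edge outside $H$. This is impossible, as $H$ is closed.

Closedness also gives $R_t^H=0$ for $t<2b$. For the remaining $t$, we use
\[
R_t^H(e,f)=2^{t/2}\sigma_e(B^t)_{\bar fe}.
\]
Let $y,y'\in\{0,\pm1\}^{F(H)}$. Since $R_t^H$ is symmetric, we may assume that $y$ has the larger support, so that $\|y'\|_1\le\|y\|\,\|y'\|$. Lemma \ref{lem:flat} gives
\[
|y^TR_t^Hy'|\le O(\log^2n)\,n^{2\theta}2^{(t-b)/2}\,\|y\|\,\|y'\| .
\]
Sorting the coordinates of a unit vector by absolute value expresses it as $\sum_jc_jy_j$, where $c_j\ge0$ and $y_j$ is a $\{0,\pm1\}$-vector with $j$ nonzero entries. By partial summation and the Cauchy--Schwarz inequality,
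\[
\sum_jc_j\|y_j\|\le\Big(\sum_{j\le3n}\frac1j\Big)^{1/2}.
\]
Hence $\|R_t^H\|\le O(\log^3n)\,n^{2\theta}2^{(t-b)/2}$, which gives (ii) for large $n$.
\end{proof}

\end{document}
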